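\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ys}{{\rm y}^\ast}
\newcommand{\WF}{{\rm WF}}
\newcommand{\Op}{{\rm Op}_h}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\Pf}{\noindent{\bf Proof:}\ }
\newcommand{\Pfof}[1]{\noindent{\bf Proof of #1:}\ }

\begin{document}

\title{The fractal Weyl law for Schr\"odinger operators with a regularizable singularity and for their smooth lifts.}
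\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the trapped set at some energy is hyperbolic and has pure dimension $1+2\nu$, a semiclassical Schr\"odinger operator has $O(h^{-\nu})$ resonances within distance $O(h)$ of that energy. The fractal Weyl conjecture predicts a lower bound of the same order. We prove it for a family of two-dimensional operators. For each small $\nu>0$ we construct a compactly supported potential in the plane, smooth except at one point, and a smooth one on a surface with Euclidean ends, for which the number of these resonances is comparable to $h^{-\nu}$ for all small $h$. For each $\nu\in]0;1[$ we construct a smooth example attaining the bound along a geometric sequence of values of $h$. Thus the exponent in the upper bound is optimal for every dimension of the trapped set between $1$ and $3$.

\vspace{2mm}
\noindent{\bf Keywords:} resonances, fractal Weyl law, chaotic scattering, singular potentials, regularization.
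\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction.}

Weyl's law relates the number of bound states to a volume in phase space. In a scattering system, resonances take the place of bound states, and only the trapped trajectories can support long-lived ones. When the dynamics is chaotic, these trajectories typically form a fractal set of volume zero. Sj\"ostrand \cite{sj} discovered that the dimension of this set bounds the number of resonances from above. It is widely expected that the dimension gives the true order of growth.

To our knowledge, this has not been proved for any differential operator with a fractal trapped set. The purpose of this paper is to provide such operators. They are built around an attractive point singularity, which we remove by lifting the Schr\"odinger equation to a cover, as Castella, Jecko and Knauf did for Coulomb singularities in \cite{cjk}. We first fix the setting.

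\subsection{The operators.}

Let $h\in]0;1]$. We consider two types of operators.
\begin{itemize}
\item[(S)] {\em Smooth type.} $(X,g)$ is a connected Riemannian surface which, outside a compact set, consists of finitely many exteriors of Euclidean discs. We take $V\in C_0^\infty(X;\R)$ and $P(h)=-h^2\Delta_g+V$.
\item[(C)] {\em Plane with one centre.} $P(h)=-h^2\Delta+V$ in ${\rm L}^2(\R^2)$. The real potential $V$ has compact support and is smooth away from $0$. Near $0$,
\[V(x)=1-|x|^{-4/3}f(|x|^{2/3})\]
with $f$ smooth and positive. Since $V\in{\rm L}^{5/4}$, $P(h)$ is defined as a form sum on ${\rm H}^1(\R^2)$.
\end{itemize}

\subsection{Resonances and the trapped set.}

The resonances are the poles of the meromorphic continuation of the cut-off resolvent from the upper half-plane. We work at energy $1$. For $\delta,\gamma>0$, let $\cN_h(\delta,\gamma)$ be the number of resonances $z$, counted with multiplicity, such that
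\[|\re z-1|\leq\delta h\quad\mbox{and}\quad\im z\geq-\gamma h.\]
The {\em trapped set} $K$ is the union of the classical trajectories of energy $1$ that are bounded in both time directions. In case (C), collisions are regularized as in Subsection~\ref{lift}. In our examples $K$ contains no collision. It is hyperbolic and locally diffeomorphic to $\R\times\cC\times\cC$, for a self-similar Cantor set $\cC$. In particular it has pure dimension, and its Hausdorff and Minkowski dimensions agree.

\subsection{The fractal Weyl conjecture.}

For operators of type (S), among others, with a hyperbolic trapped set of pure dimension $1+2\nu$, Sj\"ostrand and Zworski \cite{sz07} proved that
\begin{equation}\label{upper}
\cN_h(\delta,\gamma)\ \leq\ C\,h^{-\nu}.
\end{equation}
Similar bounds hold on hyperbolic and asymptotically hyperbolic manifolds \cite{glz,dd} and outside several convex obstacles \cite{nsz2}. The computations in \cite{lin,lsz} led to the conjecture that $h^{-\nu}$ is also a lower bound, for large enough $\gamma$. We refer to the surveys \cite{no,zs}.

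Matching lower bounds are known in situations where $K$ is a manifold, for instance a single closed trajectory \cite{gs} or an $r$-normally hyperbolic set \cite{dy}. For fractal trapped sets, the lower bounds derived from trace formulae \cite{gz,jn} are sublinear in the frequency. They amount to less than one resonance per energy window of length $h$. The closest result to ours is due to Nonnenmacher and Zworski \cite{nz}. They proved the fractal Weyl law for a Walsh quantized open baker's map, a solvable matrix model which does not come from a differential operator. For open baker's maps with the usual quantization, see the upper bounds and the numerical evidence in \cite{dj}.

\subsection{Survey.}

Our main result is the following two-sided estimate.

\begin{theorem}\label{main}
There is $\nu_0>0$ such that, for every $\nu\in]0;\nu_0[$, one can find an operator of type (C) and an operator of type (S) with the following properties.
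\begin{enumerate}
\item The trapped set is hyperbolic and has dimension $1+2\nu$.
\item There is $\gamma_0>0$ such that, for all $\delta>0$ and $\gamma\geq\gamma_0$, there is $C>0$ with
\begin{equation}\label{law}
C^{-1}h^{-\nu}\ \leq\ \cN_h(\delta,\gamma)\ \leq\ C\,h^{-\nu}
\end{equation}
for all sufficiently small $h$.
\end{enumerate}
\end{theorem}

The restriction on $\nu$ can be removed if we restrict $h$.

\begin{theorem}\label{alldim}
For every $\nu\in]0;1[$, there are an operator of type (S), whose trapped set is hyperbolic of dimension $1+2\nu$, and numbers $h_0,\gamma_0>0$, $\lambda>1$, such that, for all $\delta>0$ and $\gamma\geq\gamma_0$, (\ref{law}) holds for $h=h_0\lambda^{-j}$ and all large integers $j$.
\end{theorem}

So for no $\nu\in]0;1[$ can the right-hand side of (\ref{upper}) be replaced by $o(h^{-\nu})$. We do not prove the conjecture for general hyperbolic systems, and we give no example with a smooth potential on $\R^2$. Our proof needs the return map to be exactly affine near $K$, and the potentials are designed for that.

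The potential consists of a small radial {\em lens} facing a soft {\em wall} (Section~\ref{horseshoe}). The lens shifts the direction of a ray by a function of its angular momentum. The wall shifts the angular momentum by a function of the direction. By Abel inversion, both functions can be made affine. To get $b\geq2$ branches with the same linear part, the deflection must pass $b$ times through the backward direction, always in the same sense. A smooth non-trapping scatterer cannot do this, because of its topological degree \cite{kn}. An attractive singularity of order $|x|^{2/n-2}$, with $n=b+1$, can.

Such singularities are classically regularizable \cite{mg}. On the quantum level we use the method of \cite{cjk}, which builds on \cite{gk} and on the contradiction argument of \cite{bu} (see also \cite{lo}). After multiplication by a vanishing weight, the equation lifts to a smooth one, where one follows a putative quasimode through the collisions. The map $w\mapsto w^n$ here plays the part of the Hopf map. The lift also produces the examples of type (S). In Section~\ref{reduction} we use this method to reduce the problem to an operator on a Poincar\'e section. This is a variant of the reduction in \cite{nsz1}.

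The main new step is in Section~\ref{counting}. We index the states by the $N\asymp h^{-\nu}$ words of Ehrenfest length, a refinement familiar from the upper bounds \cite{glz}. On this space the operator factorizes, up to small errors, into a diagonal matrix, copies of one fixed block, and a permutation, somewhat as in the Walsh model \cite{nz}. An invertibility property of this single block makes a determinant as large as $2^N$ at one point, and this forces $cN$ zeros.

\section{Preliminaries.}

\subsection{Lifting the singularity.}\label{lift}

Let $b\geq2$ be even, $n=b+1$, and $0<\eps<1/10$. We identify $\R^2$ with $\C$. Let $G\geq1$ be a smooth radial function on $\R^2\setminus\{0\}$ such that
\begin{equation}\label{G}
G=1\ \mbox{ for }|x|\geq\eps,\qquad G=|x|^{2/n-2}f(|x|^{2/n})\ \mbox{ near }0,
\end{equation}
with $f$ smooth and positive. Let $W\in C_0^\infty(\R^2;\R)$ be supported in $\{x_1\geq2\}$, with $W(x_\ast)>1$ at some point $x_\ast$. We define a branched cover $\pi:X\to\R^2$, a metric $g$, and a weight $\varpi$ in two ways. Functions on $\R^2$ are identified with their pull-backs.
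\begin{itemize}
\item[(C)] Here $b=2$, $X=\C$, $\pi(w)=w^n$, $g=\pi^\ast(G|dx|^2)$, and $\varpi=1/G$. We set $P(h)=-h^2\Delta+1-G+W$ on $\R^2$.
\item[(S)] Here $X=\{w\in\C\cup\{\infty\};\,w^n\neq1\}$ and $\pi(w)=x_\ast w^n/(w^n-1)$. Let $G_\ast>0$ be smooth away from $x_\ast$, equal to $|x-x_\ast|^{2/n-2}$ near $x_\ast$, and equal to $1$ outside a compact subset of $\{W>1\}$. Put $g=\pi^\ast(GG_\ast|dx|^2)$. Let $0<\varpi\leq1$ be smooth, constant for $|x|\leq\eps$, and equal to $1$ for $|x|\geq2\eps$. We set $P(h)=-h^2\Delta_{\varpi g}+1+(W-1)/\varpi$ on $X$.
\end{itemize}
In both cases we introduce on $X$ the family
\begin{equation}\label{pencil}
\cP(\zeta)=-h^2\Delta_g+W-1-h\zeta\varpi,\qquad p=|\xi|_g^2+W-1 .
\end{equation}
A {\em trajectory} is an integral curve of the Hamilton field of $p$ in $p^{-1}(0)$, or its projection to $\R^2$. Up to a change of time, these are the trajectories of $P(h)$ at energy $1$, continued through the collisions in case (C). They avoid $\{W>1\}$, so $G_\ast$ does not affect them.

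We apply complex scaling $x\mapsto x+i\nabla F(x)$ in a region $|x|>R$ where all operators are free. Here $F$ is radial and convex, vanishes for $|x|\leq R$, has positive definite Hessian for $|x|>R$, and is a small multiple of $|x|^2$, up to a constant, near infinity. The resonances near $1$ are the eigenvalues of the scaled operator $P_F(h)$ (see \cite{sz91} and \cite[Section 4.5]{dz}). The scaled family $\cP_F(\zeta):{\rm H}^2\to{\rm L}^2$ is holomorphic and Fredholm of index zero. Its {\em characteristic values} are the $\zeta$ where it is not invertible, counted with the Gohberg--Sigal multiplicity \cite[Appendix C]{dz}. It commutes with the cyclic group of deck transformations, so it acts on each of the $n$ isotypic subspaces.

\begin{lemma}\label{smooth}
The metric $g$ and the functions $W,\varpi$ are smooth on $X$, and $P(h)$ is of type (C), resp.\ (S). For bounded $\zeta$ and small $h$, the resonances $1+h\zeta$ of $P(h)$ correspond, with multiplicities, to the characteristic values of $\cP_F$ on invariant functions in case (C), and on all functions in case (S).
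\end{lemma}
\Pf Above $0$ there is a holomorphic coordinate $w$ with $x=w^n$. In it, $g=n^2f(|w|^2)|dw|^2$ and $1/G=|w|^{2b}/f(|w|^2)$. The point above $x_\ast$ is treated in the same way. In case (S), $\pi$ is unbranched at infinity, so $X$ has $n$ Euclidean ends. Since the dimension is two, $\cP_F(\zeta)=\varpi(P_F(h)-1-h\zeta)$.

In case (C), $u\mapsto u\circ\pi$ is an isomorphism from ${\rm H}^1(\R^2)$ onto the invariant part of ${\rm H}^1(X)$. Indeed, the Dirichlet integral is conformally invariant, $G\geq1$ is form bounded, and a point has capacity zero. This map carries the form of $P_F(h)-1-h\zeta$ to $1/n$ times the form of $\cP_F(\zeta)$. So the two families are equivalent as maps ${\rm H}^1\to{\rm H}^{-1}$, and elliptic regularity on $X$ concludes the proof. \qed

From now on all functions on $X$ lie in one fixed isotypic subspace. Their wave front sets are invariant under deck transformations, and we describe them by their projections.

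\subsection{Microlocal facts.}\label{facts}

We use the semiclassical calculus of \cite{zb} and \cite[Appendix E]{dz}, with the standard quantization $\Op$. A family of functions is {\em tempered} if its ${\rm L}^2$-norm is polynomially bounded in $1/h$. The parameter $\zeta$ stays bounded.

The principal symbol of $\cP_F$ has nonpositive imaginary part and is elliptic for $|x|>R$, uniformly at infinity. The elliptic and propagation estimates \cite[Section 6.2 and Appendix E]{dz} therefore give the following. Let $u$ be tempered and $\cP_Fu=f$, where $f$ is compactly microlocalized in $p^{-1}(0)\cap\{|x|<R\}$, modulo $O(h^\infty)$ in ${\rm L}^2$.
\begin{itemize}
\item[(F1)] $\WF(u)\subset p^{-1}(0)\cap\{|x|\leq R\}$. If $\WF(u)$ is empty, then $\|u\|=O(h^\infty)$.
\item[(F2)] The backward trajectory from a point of $\WF(u)$ stays in $\WF(u)$ as long as it does not meet $\WF(f)$.
\end{itemize}
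We also need the transport of microlocal solutions (see \cite[Section 4]{sz02} and \cite{nsz1}).
\begin{itemize}
\item[(F3)] If $\cP(\zeta)u=0$ microlocally along a segment of trajectory joining two transversal sections, then the Cauchy data of $u$ on these sections are microlocally related by a Fourier integral operator which quantizes the Poincar\'e map. When the data are normalized by their flux, its principal symbol has modulus $e^{-T\im\zeta}$, where $T=\int\varpi\,dt$ along the segment.
\end{itemize}
By Lemma~\ref{smooth}, these facts apply to trajectories through the centre as well.

\section{An affine horseshoe.}\label{horseshoe}

\subsection{The lens and the wall.}

We call the disc $\{|x|\leq\eps\}$ the lens, and we write $L=x_1\xi_2-x_2\xi_1$. For each $b$, fix a smooth nonincreasing function $\vartheta$ on $[0;\infty[$ with $\vartheta(t)=1-t$ for $t\leq1-1/(2b)$ and $\vartheta(t)=0$ for $t\geq1$.

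\begin{lemma}\label{lens}
There is $G\geq1$ satisfying (\ref{G}) such that the lens turns the direction of a trajectory by the angle ${\rm sgn}(L)\,b\pi\,\vartheta(|L|/\eps)$. No trajectory stays in the lens for a time longer than $c_b\eps$, where $c_b\geq1$ depends only on $b$.
\end{lemma}
\Pf By scaling we may take $\eps=1$. For $\varrho>0$, set
\[q(\varrho)=-\varrho^2\int_\varrho^\infty\Bigl(\frac{\vartheta(t)}{t}\Bigr)'\frac{dt}{\sqrt{t^2-\varrho^2}},\qquad
r(\varrho)=\varrho\,\exp\Bigl(-b\int_\varrho^\infty q(t)\frac{dt}{t}\Bigr).\]
The function $q$ is smooth and nonnegative, and vanishes for $\varrho\geq1$. Thus $r$ is increasing and $r\leq\varrho$. Define $G(x)=\varrho^2/r(\varrho)^2$ for $|x|=r(\varrho)$.

Since $(\vartheta/t)'=-t^{-2}$ near $0$ and $\varrho^2\int_\varrho^\infty t^{-2}(t^2-\varrho^2)^{-1/2}dt=1$, the function $q$ is smooth in $\varrho^2$ near $0$, with $q(0)=1$. Hence $r^{2/n}$ is $\varrho^2$ times a smooth positive function of $\varrho^2$. Inverting this relation gives (\ref{G}).

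For $L>0$, the total polar angle swept out is
\[2\int_L^\infty\frac{L\,(1+bq(\varrho))}{\varrho\sqrt{\varrho^2-L^2}}\,d\varrho\ =\ \pi+b\pi\vartheta(L).\]
Here we used Fubini's theorem and $\int_L^t\varrho\,[(\varrho^2-L^2)(t^2-\varrho^2)]^{-1/2}d\varrho=\pi/2$. The case $L<0$ is symmetric. For $L=0$, the lifted trajectory passes from $w$ to $-w$. As $n$ is odd, it is not deflected.

Finally, $x\cdot\xi$ extends smoothly to $T^\ast X$, is bounded by $1$ in the lens, and has time derivative $2/(1+bq)$ there. So $c_b=\max(1+bq)$ works. \qed

In case (S) we choose $\varpi=1/c_b$ on the lens.

\begin{lemma}\label{wall}
There are $T_0>0$ and $W_1\in C_0^\infty(\R)$, supported in $[2;\infty[$, first nondecreasing and then nonincreasing, with maximum $2$ and with $1$ as a regular value, such that the following holds. Let $t(e)$ be the first point where $W_1=e$, and let $\tau(e)=\int_0^{t(e)}(e-W_1(t))^{-1/2}dt$. Then, for small $\theta$,
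\begin{equation}\label{tau}
\sin\theta\,\cos\theta\ \tau(\cos^2\theta)\ =\ T_0\,\theta .
\end{equation}
\end{lemma}

The proof is given in the Appendix. We fix $W(x)=W_1(x_1)W_2(x_2)$, where $W_2\in C_0^\infty(\R;[0;1])$ equals $1$ on $[-1;1]$ and satisfies $tW_2'(t)<0$ wherever $0<W_2(t)<1$. Below, {\em small $\eps$} and $O(\eps)$ are always meant uniformly in $b$.

\subsection{The return map.}

Let $\Sigma=\{x_1=1/2,\ \xi=(\cos\theta,\sin\theta),\ |\theta|<\pi/2\}$. The pair $(\theta,L)$ gives symplectic coordinates on $\Sigma$, since $dL\wedge d\theta=d\xi_2\wedge dx_2$. Our alphabet is the set of $b$ numbers
\[\cD=\Bigl\{0,\tfrac1{b-1},\tfrac2{b-1},\ldots,1\Bigr\}.\]
For $a\in\cD$, put $L_a=\eps(2a-1)(b-1)/b$, and define $\kappa_a(\theta,L)=(\theta',L')$ by
\begin{equation}\label{kappa}
L'=2T_0\theta-L,\qquad\theta'=-\theta-\frac{b\pi}{\eps}\,(L'-L_a).
\end{equation}
These affine symplectic maps share the same linear part. Its eigenvalues are $\Lambda=-\lambda$ and $1/\Lambda$, where
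\begin{equation}\label{lambda}
\lambda+\lambda^{-1}=2+2\pi bT_0/\eps,\qquad\lambda\asymp b/\eps .
\end{equation}
As $\eps\to0$, the eigendirections tend to those of $(1,0)$ and $(1,2T_0)$. The fixed points of $\kappa_0$ and $\kappa_1$ are distinct, are $O(\eps)$, and lie on the line $L=T_0\theta$, which is not an eigendirection. So there are affine symplectic coordinates $(y,\eta)$ and a number $\sigma\neq0$ such that
\begin{equation}\label{normal}
\kappa_a(y,\eta)=\bigl(\Lambda(y-a),\ \eta/\Lambda+\sigma a\bigr).
\end{equation}
Let $\cQ^t=\{|y|\leq t,\ |\eta|\leq t|\sigma|\}$. In the new coordinates the two fixed points differ by $(1,\sigma)/(1-1/\Lambda)$, and the angle between the axes is bounded below. Hence $|\theta|+|L|=O(\eps)$ on $\cQ^4$.

Put $\phi_a(y)=a+y/\Lambda$ and $I=[-2;2]$. For small $\eps$, the intervals $\phi_a(I)$ are disjoint and contained in $]-3/2;3/2[$. The set $\cC=\{\sum_{j\geq0}a_j\Lambda^{-j};\,a_j\in\cD\}$ is a self-similar Cantor set of dimension
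\begin{equation}\label{nu}
\nu=\log b/\log\lambda .
\end{equation}
The points having a bounded two-sided orbit under the maps $\kappa_a$ form the set $\cK=\cC\times\sigma\cC$.

\begin{proposition}\label{return}
Let $\eps$ be small.
\begin{enumerate}
\item If $\ys$ and $\kappa_a(\ys)$ lie in $\cQ^4$, then the trajectory from $\ys$ next meets $\Sigma$ at $\kappa_a(\ys)$. Along this segment, $T:=\int\varpi\,dt=T_0+O(\eps)$.
\item If a trajectory meets $\Sigma$ successively at $\ys_0,\ldots,\ys_j$, with $\ys_0,\ys_j\in\cQ^4$, then each $\ys_{i+1}$ equals $\kappa_a(\ys_i)$ for some $a\in\cD$.
\item A trajectory that is bounded in the past meets $\Sigma$ infinitely often, at points whose distance to $\cK$ tends to $0$ in the past.
\item The trapped set is the flow-out of $\cK$, or its preimage in $T^\ast X$ in case (S). It is hyperbolic and has dimension $1+2\nu$.
\end{enumerate}
\end{proposition}
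\Pf {\bf 1)} Consider a ray with $\theta,L=O(\eps)$. Until it comes back, it stays in $|x_2|\leq1$, where $W=W_1(x_1)$. Its incoming line crosses $\{x_1=0\}$ at $x_2=-L/\cos\theta$. The reflected line has direction $\pi-\theta$ and crosses $\{x_1=0\}$ at $x_2+2\sin\theta\,\tau(\cos^2\theta)$. By (\ref{tau}), its angular momentum is $L'=2T_0\theta-L$.

The lens preserves $L'$. If $|L'|\leq\eps(1-1/(2b))$, Lemma~\ref{lens} gives the new direction $\pi-\theta-b\pi L'/\eps$ modulo $2\pi$, because $b$ is even. As $b\pi L_a/\eps$ is an odd multiple of $\pi$, this is the $\theta'$ of (\ref{kappa}). The condition on $L'$ holds here, since $|\theta|+|\theta'|<\pi/2$ in (\ref{kappa}) implies $|L'-L_a|<\eps/(2b)$. The disc $|x|\leq2\eps$ contributes $O(\eps)$ to $T$, by Lemma~\ref{lens} and the choice of $\varpi$. The rest of the segment contributes $\tau(1)+O(\eps)=T_0+O(\eps)$.

{\bf 2)} Between two crossings of $\Sigma$, the trajectory is sent back by $W$ and then passes once through the lens. Outside the lens, $x_2\ddot x_2=-2W_1x_2W_2'\geq0$, so $x_2^2$ is convex in time. Thus $x_2=O(\eps)$ along every arc that goes from $\cQ^4$, or from the lens, to the lens. Such an arc is straight in $1/2\leq x_1\leq2$, so $\theta=O(\eps)$. Therefore $\theta,L=O(\eps)$ at all the points $\ys_i$. At each passage through the lens, $b\pi\vartheta(|L'|/\eps)$ is then within $O(\eps)$ of an odd multiple of $\pi$. This forces $\vartheta>1/(2b)$, where $\vartheta$ is affine, and gives (\ref{kappa}) for some $a$.

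{\bf 3)} The potential $W$ alone has no bounded trajectory at energy $1$. On such a trajectory $x_2^2$ would be bounded and convex, hence constant. Then either $W$ vanishes along it, or $W_2=1$ and $x_1$ moves in the potential $W_1$. Both motions are unbounded. Considering limit sets, we see that $W$ has no bounded half-trajectory either.

So a trajectory bounded in the past visits the lens infinitely often. By Lemma~\ref{lens}, it leaves the lens each time, and it must cross $\Sigma$ in order to come back. As in 2), the crossings form a bounded backward orbit of the maps $\kappa_a$. By (\ref{normal}), this orbit approaches $\cK$.

{\bf 4)} The same argument shows that the crossings of a trapped trajectory lie in $\cK$. The converse follows from 1). The return map is given near $\cK$ by (\ref{normal}), which yields the hyperbolicity and the dimension. Since $|L_a|\geq\eps/b$, we have $|L|\geq\eps/(2b)$ on $\cK$, so no collision occurs. \qed

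\section{Reduction to the section.}\label{reduction}

For $l\geq1$ and $v=(v_0,\ldots,v_{l-1})\in\cD^l$, put $\phi_v=\phi_{v_0}\circ\cdots\circ\phi_{v_{l-1}}$. Let $I_l$ be the union of the disjoint intervals $\phi_v(I)$. Fix $\chi_0\in C_0^\infty(]-2;2[;[0;1])$ equal to $1$ on $[-3/2;3/2]$, and set $\chi_l=\sum_v\chi_0\circ\phi_v^{-1}$. This function is supported in $I_l$ and equals $1$ near $I_{l+1}$. The map $\kappa_a$ is quantized by the unitary operator
\[(U_af)(y)=\lambda^{-1/2}\,e^{i\sigma ay/h}f(\phi_a(y)).\]
We write $\cQ_a=\phi_a(I)\times[-2|\sigma|;2|\sigma|]$ and
\[\gamma_0=2T_0^{-1}\log(1/\eps).\]

\begin{proposition}\label{monodromy}
Let $\eps$ be small and $\Omega\subset\C$ be bounded and open. There are symbols $\beta_a=\beta_a(y,\eta;\zeta,h)$, bounded in $C_0^\infty(\R^2)$, with the following properties. For every $l\geq1$ and all small $h$, there is a holomorphic family $M(\zeta)$, $\zeta\in\Omega$, of operators on ${\rm L}^2(I_l)$ with smooth kernels, such that:
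\begin{enumerate}
\item The characteristic values of $\cP_F$ in $\Omega$ are the zeros of $\det(1-M(\zeta))$, with multiplicities.
\item $M=\sum_aU_a\Op(\beta_a)\chi_l+O(h^\infty)$ as a map ${\rm L}^2(I_l)\to{\rm H}^m(I_l)$, for every $m$.
\item Let $\beta_\ast=\max_a\sup|\beta_a|$. Then $\beta_\ast\leq2\max(e^{-T_0\im\zeta/2},e^{-2T_0\im\zeta})$. If $|\im\zeta|\leq\gamma_0$, then
\begin{equation}\label{modulus}
\beta_\ast\leq2e^{-T_0\im\zeta},\qquad|\beta_a|\geq\tfrac12e^{-T_0\im\zeta}\ \mbox{ on }\cK\cap\cQ_a.
\end{equation}
\end{enumerate}
\end{proposition}
\Pf We cut the flow at $\cK$ and treat the cut as a trace class perturbation.

$\bullet$ {\em The cut.} Over the strip $1/4<x_1<2$ the cover is trivial. We identify a function with its restriction to one sheet, where $\cP=-h^2\Delta-z$ with $z=1+h\zeta$. Let $\cF$ be a Fourier integral operator on ${\rm L}^2(\R)$, with compactly supported kernel, quantizing $(y,\eta)\mapsto(x_2,\xi_2)$. We take it microsupported in $\cQ^4$ and microlocally unitary near $\cQ^3$.

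Call {\em beam} the set of points over the strip that lie on the rays through $\cQ^4$. Let $\psi_0(\xi_2)$, $\psi_+(\xi)$, $\chi_2(x_2)$ be cut-offs equal to $1$ near the beam, with $\psi_0$ supported in $]-1;1[$ and $\psi_+$ supported near $(1,0)$. Let $\chi_+(x)$ be a cut-off supported in $1/3<x_1<2/3$ and equal to $1$ near the base points of $\cQ^4$. Let $\chi_-(x_1)$ be smooth, equal to $0$ for $x_1\leq1$ and to $1$ for $x_1\geq3/2$. Define
\begin{gather*}
Jf=e^{i(x_1-1/2)\sqrt{z-h^2D_2^2}/h}\,\psi_0(hD_2)\cF f,\\
R_+u=\cF^\ast\bigl[(\psi_+(hD)\chi_+u)|_{x_1=1/2}\bigr],\qquad R_-f=[-h^2\Delta,\chi_-]\,\chi_2Jf .
\end{gather*}
Then $Jf$ solves the free equation, and $R_+J=1$ microlocally near $\cQ^3$. A microlocal solution $u$ along a ray through $\cQ^3$ equals $JR_+u$ there.

Let $\psi\in C_0^\infty(]-2|\sigma|;2|\sigma|[;[0;1])$ equal $1$ for $|\eta|\leq3|\sigma|/2$. Put
\[A=\psi(hD_y)\chi_l,\qquad\cP^\flat=\cP_F+R_-AR_+ .\]
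Note that $A=1$ microlocally near $I_{l+1}\times[-5|\sigma|/4;5|\sigma|/4]$, a set containing $\cK$.

$\bullet$ {\em Propagation.} Let $u,f$ be tempered, with $\cP^\flat u=R_-Af+O(h^\infty)$, and let $v=R_+u$. Then $\cP_Fu=R_-A(f-v)+O(h^\infty)$. So $u-\chi_-JA(f-v)$ is a microlocal solution along the rays through $\cQ^3$. As $R_+\chi_-=0$, we get, microlocally along these rays,
\begin{equation}\label{jump}
u=Jv\ \mbox{ for }x_1<1,\qquad u=Jv+\chi_-JA(f-v)\ \mbox{ in the whole strip}.
\end{equation}
In particular $u=J(Af+(1-A)v)$ for $x_1>3/2$. Let $S_f=\WF(JAf)\cap\{1\leq x_1\leq3/2\}$. We claim that
\begin{equation}\label{claim}
\mbox{the backward trajectory from any point of $\WF(u)$ meets $S_f$.}
\end{equation}
Suppose that one of them does not. By (F2) and (\ref{jump}), it stays in $\WF(u)$, so it is bounded by (F1). By (\ref{jump}) again, none of its crossings of $\Sigma$, except perhaps the latest one, lies in the open set where $A=1$ microlocally. This contradicts Part 3 of Proposition~\ref{return}.

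$\bullet$ {\em The cut operator is invertible.} There is $j_0$ such that $\|u\|\leq h^{-j_0}\|\cP^\flat u\|$ for all $\zeta\in\Omega$ and small $h$. Otherwise we could find $h_j\leq1/j$, $\zeta_j\in\Omega$, and normalized $u_j$ with $\|\cP^\flat u_j\|\leq h_j^j$. By (\ref{claim}) with $f=0$, their wave front set would be empty, in contradiction with (F1). Having index zero, $\cP^\flat$ is invertible, and its inverse is polynomially bounded.

Now $\cP_F=(1-R_-AR_+(\cP^\flat)^{-1})\cP^\flat$. So the characteristic values are the zeros of the determinant of the first factor. Since $A=A1_{I_l}$, this determinant equals $\det(1-M)$, where
\[M=1_{I_l}R_+(\cP^\flat)^{-1}R_-A .\]
This proves Part 1.

$\bullet$ {\em The structure of $M$.} Let $f$ be tempered, $u=(\cP^\flat)^{-1}R_-Af$ and $v=R_+u$. By (\ref{claim}) and Part 2 of Proposition~\ref{return}, each point of $\WF(v)$ is obtained from a point of $\WF(Af)\subset\cQ^2$ by one or more maps $\kappa_a$. By (\ref{normal}), $|\eta|\leq5|\sigma|/4$ on $\WF(v)$. If such a point lies above $I_l$, its predecessor lies in
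\[Y=I_{l+1}\times[-2|\sigma|;2|\sigma|]\ \subset\ \textstyle\bigcup_a\cQ_a .\]
On $Y$, $(1-A)v$ vanishes microlocally.

By (F3) and Part 1 of Proposition~\ref{return}, the transport from $x_1=7/4$ back to $\Sigma$ is given near $\cQ_a$ by a Fourier integral operator $\cU_a$ quantizing $\kappa_a$. We cut it off to a small neighbourhood of $\cQ_a$, and we write $\cU=\sum_a\cU_a$. Over $I_l$, both $v$ and $\cU Af$ have their wave front sets in the image of $Y$. There they agree microlocally, by (\ref{jump}). As $f$ and $\zeta$ may depend arbitrarily on $h$, we obtain $M=1_{I_l}\cU A+O(h^\infty)$. This holds in all Sobolev norms, because the ranges are compactly microlocalized.

Finally, $\cU_a\psi(hD_y)$ and $U_a$ quantize the same map, so $\cU_a\psi(hD_y)=U_a\Op(\beta_a)+O(h^\infty)$, with $\beta_a$ independent of $l$. This is Part 2. The flux density on $\Sigma$ is proportional to $\cos\theta$, and a change of sheet contributes a factor of modulus one. Hence, by (F3),
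\[|\beta_a|=\psi_a\,(\cos\theta/\cos\theta')^{1/2}\,e^{-T\im\zeta}+O(h),\]
where $0\leq\psi_a\leq1$ and $\psi_a=1$ on $\cK\cap\cQ_a$. Part 3 follows, since $\theta,\theta'$ and $T-T_0$ are $O(\eps)$, and $\eps\gamma_0\to0$. \qed

\section{Counting the zeros.}\label{counting}

For $m\geq1$, we equip ${\rm H}^m(I)$ with the Hilbert norm given by
\[\|f\|_m^2=\sum_{j<m}|f^{(j)}(0)|^2+\|f^{(m)}\|^2_{{\rm L}^2(I)} .\]
Let $\Pi$ be the orthogonal projection onto the polynomials of degree less than $m$. On direct sums we use the $\ell^2$-norm, and $\Pi$ acts on each component. Throughout, $l$ is large but independent of $h$.

\subsection{Words of Ehrenfest length.}

Let $s_0\in]0;1]$ be a constant, to be fixed in Lemma~\ref{block}. For small $h$, let $k\geq1$ be the integer such that
\begin{equation}\label{s}
s:=\sigma\Lambda^{1-k-l}/h\quad\mbox{satisfies}\quad s_0\leq|s|<s_0\lambda .
\end{equation}
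Consider the words $\omega=(\omega_{-k},\ldots,\omega_{l-1})\in\cD^{k+l}$. By (\ref{nu}), their number is
\[N=b^{k+l}\asymp h^{-\nu}.\]
We set
\[\phi_\omega=\phi_{\omega_0}\circ\cdots\circ\phi_{\omega_{l-1}},\qquad\eta_\omega=\sigma\sum_{j=1}^k\omega_{-j}\Lambda^{1-j}.\]
The point $(\phi_\omega(0),\eta_\omega)$ belongs to $\cK\cap\cQ_{\omega_0}$. Let $\beta_\omega$ be the value of $\beta_{\omega_0}$ at this point.

We define an operator on $\bigoplus_\omega{\rm L}^2(\phi_\omega(I))$ as follows. Its entry from $\omega$ to $\omega'$ is $1_{\phi_{\omega'}(I)}M1_{\phi_\omega(I)}$ if $\omega'_j=\omega_{j+1}$ for $-k\leq j\leq-1$, and $0$ otherwise. Every periodic sequence of intervals of $I_l$ lifts to exactly one periodic sequence of words obeying this rule. So all powers of this operator have the same traces as those of $M$.

We write the component of index $\omega$, at the point $y=\phi_\omega(u)$, as $e^{i\eta_\omega y/h}f_\omega(u)$. Since the kernels are smooth, this gives a trace class operator $\cL(\zeta)$ on $\bigoplus_\omega{\rm H}^m(I)$, holomorphic in $\zeta$, with
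\begin{equation}\label{det}
\det(1-\cL(\zeta))=\det(1-M(\zeta)).
\end{equation}

Let $c,e\in\cD$ denote letters and $w$ a word of length $k+l-1$. Define $\cS$ by
\begin{equation}\label{S}
(\cS f)_{we}=F_w\circ\phi_e,\qquad F_w(u)=\sum_{c\in\cD}e^{iscu}f_{cw}(u).
\end{equation}
Up to a permutation of the components, $\cS$ is a direct sum of copies of one $b\times b$ block.

\begin{lemma}\label{factor}
We have $\cL=\lambda^{-1/2}\cS B+O(h^\infty)$, where $B={\rm diag}(e^{it_\omega}B_\omega)$ and the $t_\omega$ are real. For each $\alpha>0$, if $l$ is large enough and then $h$ is small enough,
\begin{gather}
\|B_\omega f\|_{{\rm H}^j}\leq C_m(\beta_\ast+\alpha)\|f\|_{{\rm H}^j}\quad(0\leq j\leq m),\label{B1}\\
\|(B_\omega f)^{(m)}\|_{{\rm L}^2}\leq(\beta_\ast+\alpha)\bigl(\|f^{(m)}\|_{{\rm L}^2}+C_m\|f\|_{{\rm H}^{m-1}}\bigr),\label{B2}\\
\|B_\omega f-\beta_\omega\chi_0f\|_{C^{m-1}(I)}\leq\alpha\|f\|_m .\label{B3}
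\end{gather}
Here $C_m$ depends only on $m$ and $\chi_0$.
\end{lemma}
\Pf We use Part 2 of Proposition~\ref{monodromy}. By pseudolocality, the entry from $\omega$ to $\omega'$ is $O(h^\infty)$ unless $\omega=cw$ and $\omega'=we$ for some $c,w,e$. In that case only the term $a=\omega_0$ contributes. Conjugating $\Op(\beta_a)\chi_l$ by the phase and by $\phi_\omega$ gives
\[B_\omega=\beta_a\bigl(\phi_\omega(u),\ \eta_\omega+h\Lambda^lD_u\bigr)\,\chi_0 .\]
If $y'=\phi_{\omega'}(u)$, then $\phi_a(y')=\phi_\omega(\phi_e(u))$. Write $\eta_\omega=\eta^0+\sigma c\Lambda^{1-k}$, so that $\eta_{\omega'}=\sigma a+\eta^0/\Lambda$. The total phase is
\begin{align*}
\frac{\sigma ay'+\eta_\omega\phi_a(y')-\eta_{\omega'}y'}{h}&=\frac{\eta^0a+\sigma c\Lambda^{1-k}\phi_\omega(\phi_e(u))}{h}\\
&=t_\omega+sc\,\phi_e(u),
\end{align*}
where $t_\omega$ depends only on $\omega$ and $h$. This gives the factorization.

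The symbol of $B_\omega$ has $u$-derivatives of size $O(\lambda^{-l})$. A semiclassical operator has ${\rm L}^2$-norm at most the supremum of its symbol, up to $o(1)$. Commuting with $\partial_u$, we get (\ref{B1}) and (\ref{B2}). Replacing the second argument of $\beta_a$ by $\eta_\omega$ causes an error $O((h\lambda^l)^{1/4})$ as a map from ${\rm H}^m$ to ${\rm H}^{m-1/4}\subset C^{m-1}$. Replacing then the first one by $\phi_\omega(0)$ causes an error $O(\lambda^{-l})$. This proves (\ref{B3}). \qed

As $|s|<\lambda$, the norm of $\cS$ is bounded independently of $h$ and $l$. By Part 3 of Proposition~\ref{monodromy}, given $m$, we can therefore fix $H>0$, and then take $\alpha$ small, so that
\begin{equation}\label{top}
\|\cL(\zeta)\|\leq1/8\quad\mbox{for }\ \im\zeta\geq H,\ \zeta\in\Omega .
\end{equation}

\subsection{The upper bound.}

\begin{proposition}\label{ub}
Let $\eps$ be small. In any fixed bounded set, $\cP_F$ has $O(h^{-\nu})$ characteristic values.
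\end{proposition}
\Pf We work in a rectangle $\Omega$ that contains the closure of the given set and reaches above the height $H$. The bound on $\beta_\ast$ depends only on the lower edge of $\Omega$. We choose $m$ such that $b^{1/2}\lambda^{-m}(\beta_\ast+1)\leq1/8$, and then $H$ and $l$. The intervals $\phi_e(I)$ are disjoint, so (\ref{S}), (\ref{B1}), (\ref{B2}) and interpolation give
\[\|\cL f\|_m\leq\tfrac14\|f\|_m+C\|f\|_{{\rm H}^{m-1}}.\]
The embedding ${\rm H}^m(I)\subset{\rm H}^{m-1}(I)$ is compact. Hence there is an orthogonal projection $\Pi'$, of fixed finite rank in each component, with $\|\cL(1-\Pi')\|\leq1/2$. The zeros of (\ref{det}) are those of
\[D'(\zeta)=\det\bigl(1-\cL\Pi'(1-\cL(1-\Pi'))^{-1}\bigr).\]
The operator subtracted from $1$ is bounded and has rank $O(N)$. Thus $\log|D'|\leq CN$ on $\Omega$. By (\ref{top}), $\log|D'(iH)|\geq-CN$. Jensen's formula gives the result. \qed

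\subsection{One block.}

We distinguish two situations.
\begin{itemize}
\item[(I)] $b=2$, $m=2$, and $s$ is any number allowed by (\ref{s}).
\item[(II)] $b$ is any even number, $m=1$, and $|s|=2\pi(b-1)^2/b$.
\end{itemize}
Let $\cS_0$ be the restriction of $\Pi\cS$ to the range of $\Pi$.

\begin{lemma}\label{block}
For every $\alpha_0>0$, there is $s_0\in]0;1]$ such that, for small $\eps$, the following holds in both situations. The operator $\cS_0$ is invertible, and there are numbers $\Gamma_0,\Gamma_1>0$ and $\Gamma_2\geq1$, independent of $l$, with
\begin{gather*}
\|(1-\Pi)\cS\|\leq\Gamma_0,\qquad\|\cS_0^{-1}\|\leq\Gamma_1,\qquad\|\cS_0^{-1}\Pi\cS\|\leq\Gamma_2,\\
\Gamma_0\Gamma_1\Gamma_2\leq\alpha_0,\qquad1\leq12\lambda^{1/2}\Gamma_1\leq(e\,\eps)^{-2}.
\end{gather*}
In the last inequality, $e$ is Euler's number.
\end{lemma}
\Pf It suffices to consider one block $(f_c)_{c\in\cD}\mapsto(F\circ\phi_a)_{a\in\cD}$, where $F=\sum_ce^{isc\,\cdot}f_c$.

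{\bf (I)} Let $\mu=(1+|s|)/\lambda\leq s_0+1/\lambda$. Since
\[F''=f_0''+e^{is\,\cdot}(f_1''+2isf_1'-s^2f_1),\]
we have $\|(F\circ\phi_a)''\|_{{\rm L}^2(I)}\leq C(\lambda^{-3/2}+\mu^2)\|f\|_2$. So we may take $\Gamma_0=C\mu^{3/2}$.

The Taylor coefficients of $F\circ\phi_a$ at $0$ are $F(a)$ and $-\mu F'(a)/(1+|s|)$. The map
\[{\cal G}:\ f\mapsto\Bigl(F(0),\ \frac{F'(0)}{1+|s|},\ F(1),\ \frac{F'(1)}{1+|s|}\Bigr)\]
is bounded, uniformly in $s$. On affine functions $f_c=p_c+q_cu$, it is a $4\times4$ matrix. To compute its determinant we eliminate $p_0,q_0$ by means of $F(0)=F'(0)=0$. This leaves
\[F=p_1(e^{isu}-1-isu)+q_1u(e^{isu}-1).\]
The map $(p_1,q_1)\mapsto(F(1),F'(1))$ has determinant $(e^{is}-1)^2+s^2e^{is}$. So the modulus of the $4\times4$ determinant is
\[d(s)=\frac{s^2-4\sin^2(s/2)}{(1+|s|)^2}.\]
It never vanishes for $s\neq0$. We may therefore take $\Gamma_1=C/(d\mu)$ and $\Gamma_2=C/d$, which gives $\Gamma_0\Gamma_1\Gamma_2\leq C\mu^{1/2}d^{-2}$.

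For $|s|\geq1$, $d$ is bounded below by an absolute constant, and we make the product small by the choice of $s_0$ and then of $\eps$. For $s_0\leq|s|\leq1$, $d$ is bounded below in terms of $s_0$, while $\mu\leq2/\lambda$. Again the product is small when $\eps$ is. Finally, $1\leq\lambda^{1/2}\Gamma_1\leq C_{s_0}\lambda^{3/2}=O(\eps^{-3/2})$.

{\bf (II)} Here $(e^{isca})_{a,c}$ is the discrete Fourier matrix, that is, $b^{1/2}$ times a unitary matrix. So $\Gamma_1=b^{-1/2}$, and $\lambda^{1/2}\Gamma_1\asymp\eps^{-1/2}$ by (\ref{lambda}).

Extend the $f_c$ boundedly to $2\pi$-periodic ${\rm H}^1$-functions, and expand them in Fourier series. The sum over the frequencies of the $\ell^2(\cD)$-norms of the coefficients is at most $C\|f\|_1$. Applying the Fourier matrix at each frequency, we get, for $|t|\leq1$,
\begin{equation}\label{sieve}
\Bigl(\sum_a|F(a+t)|^2\Bigr)^{1/2}\leq Cb^{1/2}\|f\|_1 .
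\end{equation}
With $t=0$, this shows that we may take $\Gamma_2=C$.

Next, $F'=\sum_ce^{isc\,\cdot}(iscf_c+f_c')$. To the first sum we apply (\ref{sieve}), with $|sc|\leq2\pi b$. For the second we use the Cauchy--Schwarz inequality in $c$ and the disjointness of the $\phi_a(I)$. We obtain
\[\Bigl(\sum_a\|(F\circ\phi_a)'\|^2_{{\rm L}^2(I)}\Bigr)^{1/2}\leq Cb^{1/2}\bigl(b/\lambda+\lambda^{-1/2}\bigr)\|f\|_1 .\]
So $\Gamma_0=C(b\eps)^{1/2}$ works, and $\Gamma_0\Gamma_1\Gamma_2\leq C\eps^{1/2}$. All these constants are independent of $b$. \qed

\subsection{The lower bound.}

\begin{proposition}\label{lb}
Let $\eps$ be small and $\delta>0$. In situation (I), and in situation (II), $\cP_F$ has at least $c\,h^{-\nu}$ characteristic values with $|\re\zeta|\leq\delta$ and $\im\zeta\geq-\gamma_0$, for some $c>0$ and all small $h$ concerned.
\end{proposition}
\Pf We apply Lemma~\ref{block} with a small absolute constant $\alpha_0$, specified below. Define $\gamma_h\in[0;\gamma_0-2/T_0]$ by
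\[\lambda^{-1/2}e^{T_0\gamma_h}=12\Gamma_1,\]
and let
\[\Omega_h=\{|\re\zeta|<\delta,\ -\gamma_h-1/T_0<\im\zeta<H+1\}.\]
Put $\cL_1=(1-\Pi)\cL$. By (\ref{modulus}), (\ref{B1}) and Lemma~\ref{block}, we have $\|\cL_1\|\leq C\Gamma_0\Gamma_1$ on $\Omega_h$, with an absolute constant $C$. We fix $\alpha_0$ such that
\begin{equation}\label{L1}
\|\cL_1\|\leq1/(32\Gamma_2)\quad\mbox{on }\Omega_h .
\end{equation}
Let $E(\zeta)$ be the restriction of $\Pi\cL(1-\cL_1)^{-1}$ to the range of $\Pi$, which has dimension $mN$. Then $\det(1-\cL)=\det(1-\cL_1)\,D$, where
\[D(\zeta)=\det(1-E(\zeta)).\]
So $D$ has the same zeros as (\ref{det}) in $\Omega_h$. Since $E$ is bounded,
\begin{equation}\label{D1}
\log|D|\leq CN\quad\mbox{on }\Omega_h .
\end{equation}

$\bullet$ {\em $D$ is large at $\zeta=-i\gamma_h$.} The operator $\Pi\cS$ only involves derivatives of order less than $m$ at the points of $\cD$, near which $\chi_0=1$. By (\ref{B3}),
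\[\Pi\cL=\Pi\cS\,{\bf b}+O(\alpha)+O(h^\infty),\qquad{\bf b}=\lambda^{-1/2}\,{\rm diag}(e^{it_\omega}\beta_\omega).\]
By (\ref{modulus}), the entries of ${\bf b}$ have modulus between $6\Gamma_1$ and $24\Gamma_1$.

Let $v=\Pi v$ be a unit vector. Write $(1-\cL_1)^{-1}v=v+v'$, where $\|v'\|\leq1/(16\Gamma_2)$ by (\ref{L1}). Then
\[\cS_0^{-1}Ev={\bf b}v+\cS_0^{-1}\Pi\cS\,{\bf b}v'+O(\alpha)+O(h^\infty).\]
The first term has norm at least $6\Gamma_1$, and the second at most $3\Gamma_1/2$. For $\alpha$ and $h$ small, the sum has norm at least $3\Gamma_1$. Since $\|\cS_0^{-1}\|\leq\Gamma_1$, we get $\|Ev\|\geq3$. So every eigenvalue of $E$ has modulus at least $3$, and
\begin{equation}\label{D2}
\log|D(-i\gamma_h)|\geq N\log2 .
\end{equation}

$\bullet$ {\em $D$ is subexponential for $\im\zeta>H$.} There, by (\ref{top}), we can expand $\log D=-\sum_{i\geq1}i^{-1}{\rm tr}\,E^i$, and then expand $(1-\cL_1)^{-1}$. This gives a sum of traces of products of the factors $\Pi\cL$ and $\cL_1$, each product beginning with $\Pi\cL$. There are at most $2^j$ products of length $j$. Each has rank at most $mN$ and norm at most $8^{-j}$. So the lengths $j>j_0$ contribute at most $mN4^{-j_0}$.

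Now fix $j\leq j_0$. By Lemma~\ref{factor} and (\ref{S}), each factor shifts the word by one letter, up to $O(h^\infty)$. So the diagonal entry of a product at $\omega$ is $O(h^\infty)$ unless $\omega$ has period $j$. There are at most $b^j$ such words, and each entry has rank at most $m$. The lengths $j\leq j_0$ therefore contribute $O_{j_0}(1)$. Letting $j_0$ grow, we obtain
\begin{equation}\label{D3}
\log|D|=o(N)\quad\mbox{uniformly on }\Omega_h\cap\{\im\zeta>H\}.
\end{equation}

$\bullet$ {\em Conclusion.} Suppose that $D$ has $o(N)$ zeros in $\Omega_h$ along some sequence $h\to0$. We may assume that $\gamma_h\to\gamma_\ast$. Let $\Omega_\ast$ be the rectangle defined like $\Omega_h$, with lower edge at $-\gamma_\ast-1/(2T_0)$. The functions $U_h=N^{-1}\log|D|$ are subharmonic on $\Omega_\ast$. They are bounded above by (\ref{D1}), and they do not tend to $-\infty$, by (\ref{D3}).

By \cite[Theorem 4.1.9]{ho}, a subsequence converges in ${\rm L}^1_{\rm loc}$ to a subharmonic function $U$. The measure $\Delta U_h$ is $2\pi/N$ times the counting measure of the zeros, so $U$ is harmonic. By (\ref{D3}), it vanishes on an open set, hence on all of $\Omega_\ast$. The same theorem then gives $\limsup\sup U_h\leq0$ on compact subsets of $\Omega_\ast$. This contradicts (\ref{D2}). \qed

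\medskip
\Pfof{Theorem~\ref{main}} Take $b=2$. As $\eps$ runs over an interval $]0;\eps_0[$, the number $\nu$ in (\ref{nu}) runs over an interval $]0;\nu_0[$. Consider the operators (C) and (S) of Subsection~\ref{lift}, with the functions $G$ and $W$ of Section~\ref{horseshoe}. Part 1 of the theorem is contained in Proposition~\ref{return}. Part 2 follows from Lemma~\ref{smooth} and from Propositions~\ref{ub} and~\ref{lb}, in situation (I), applied to the relevant isotypic subspaces. \qed

\medskip
\Pfof{Theorem~\ref{alldim}} Let $\nu\in]0;1[$. Take $b$ even and large, put $\lambda=b^{1/\nu}$, and define $\eps$ by (\ref{lambda}). Then $\eps\asymp b^{1-1/\nu}$ is as small as required, because our smallness conditions do not depend on $b$. Consider the operator (S), and set
\[h_0=\frac{|\sigma|\,b}{2\pi(b-1)^2}.\]
For $h=h_0\lambda^{-j}$ and $k+l-1=j$, we have $|s|=2\pi(b-1)^2/b$. This value satisfies (\ref{s}), since $\lambda/b$ is large. So we are in situation (II), and we conclude as before. \qed

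\appendix
\section{Construction of the wall.}

We prove Lemma~\ref{wall}. Start from a smooth bump $W_1$ with maximum $2$, whose support begins at some $d\geq2$, and whose derivative does not vanish where $0<W_1<2$. In terms of the inverse $t(v)$ of its rising part,
\[\tau(e)=d\,e^{-1/2}+\int_0^et'(v)\,(e-v)^{-1/2}\,dv .\]
We may add to $t'$ any function in $C_0^\infty(]0;2[)$ which keeps it positive. The rest of the bump is then translated accordingly. We need $\tau=T_0\Phi$ near $e=1$, where
\[\Phi(1-u^2)=\frac{\arcsin u}{u\sqrt{1-u^2}}=1+\tfrac23u^2+\cdots\]
The function $\Phi$ is analytic near $1$, with $\Phi(1)=1$ and $\Phi'(1)=-2/3$.

We first arrange that $\tau'(1)/\tau(1)=-2/3$. For $1/2<v<3/4$, the logarithmic derivative of $e\mapsto(e-v)^{-1/2}$ at $e=1$ is less than $-1$. So, by adding to $t'$ a large nonnegative function supported in this range, we obtain $\tau'(1)/\tau(1)<-2/3$. If we now let $d$ increase to infinity, this ratio tends to $-1/2$. It thus takes the value $-2/3$ for some $d$. Put $T_0=\tau(1)$.

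Let $\chi\in C_0^\infty(]-1;1[)$ equal $1$ near $0$. For small $\alpha>0$, set
\[\tau_1(e)=\chi\Bigl(\frac{e-1}{\alpha}\Bigr)\bigl(T_0\Phi(e)-\tau(e)\bigr),\qquad
j(v)=\frac1\pi\int_0^v\frac{\tau_1'(e)}{\sqrt{v-e}}\,de .\]
Since $T_0\Phi-\tau$ vanishes to second order at $1$, we have $\tau_1'=O(\alpha)$. So $j$ is smooth, vanishes for $v\leq1-\alpha$, and is $O(\alpha)$ on $[0;2]$. By Abel's formula, $\int_0^ej(v)(e-v)^{-1/2}dv=\tau_1(e)$.

We cut $j$ off smoothly between $5/4$ and $3/2$, and add it to $t'$. For small $\alpha$, the sum is still positive. The new function $\tau$ equals $T_0\Phi$ near $1$, which is (\ref{tau}). \qed

\end{document}
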